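\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\title{Universal flops and derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

In [Na], Namikawa studies the stratified Mukai flop by placing it inside a larger flop, the stratified Atiyah flop. This paper constructs such an enlargement for every flop of smooth complex varieties. By a {\em flop} we mean a diagram
$$X \stackrel{s}\rightarrow {\bar X} \stackrel{s^+}\leftarrow X^+$$
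of two small, projective, crepant resolutions of a normal quasi-projective variety. No condition is put on the Picard numbers. We write $D(X)$ for the bounded derived category of coherent sheaves. The following question of Bondal and Orlov lies behind [Na].
\vspace{0.12cm}

{\bf Problem 1}. {\em Does every flop give an equivalence $D(X^+)\cong D(X)$?}
\vspace{0.12cm}

The answer is yes for standard flops [B-O], for threefolds [Br], for one-dimensional fibers [vB], for stratified Mukai flops [CKL], and, locally on $\bar X$, for symplectic resolutions [Kal]. Recently Rampazzo and Zhang [R-Z] classified the flops resolved by one smooth blowing-up on each side, and proved the equivalence for them up to dimension $15$. In several known cases, many flops are governed by a single one.
\vspace{0.12cm}

{\bf Examples}. (1) ([Re], [Pi], [Ka-Mo], [C-M]): A threefold flop is locally pulled back from the versal deformation of a partially resolved Du Val singularity. For an irreducible flopping curve, six such families suffice.

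(2) ([Na], [Na 2]): A flop of symplectic resolutions extends to their Poisson deformations. For a stratified Mukai flop this produces the stratified Atiyah flop.
\vspace{0.12cm}

In general neither a Du Val section nor a symplectic form is available.
\vspace{0.12cm}

{\bf Problem 2}. {\em Is every flop locally pulled back from a canonical maximal one? If so, what determines this flop, and does it control the equivalences?}
\vspace{0.12cm}

We answer Problem 2 in all dimensions. Take $p\in\bar X$, embed a neighborhood of $p$ in a smooth variety, and let $A$ be the completion of that variety at $p$. The {\em fiber} of the flop is the derived scheme $F:=X\times^{\bL}_A\{p\}$. In other words, it is the usual fiber, with the Koszul complex of the coordinates of $A$ as its structure sheaf. We mark $F$ by the restriction of a line bundle on $X$ whose proper transform on $X^+$ is ample. We shall prove the following.
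\vspace{0.12cm}

(A) {\em The deformations of $F$ are unobstructed. The total space of its semiuniversal family is one side of a flop $\cX\to\bar\cX\leftarrow\cX^+$ of smooth algebraic varieties. This flop is rigid, that is, the higher direct images of $T_{\cX}$ vanish. Every flop with the same marked fiber is, after completion, a pull-back of it} (Theorem (2.6)).
\vspace{0.12cm}

(B) {\em Pull-back is a bijection from the relative equivalences of the completed universal flop to those of the given one. Thus, locally, Problem 1 depends only on the marked fiber, and it holds for all flops if it holds for the rigid ones} (Theorem (3.4)).
\vspace{0.12cm}

(C) {\em The stratified Atiyah flop is the universal flop of the stratified Mukai flop. Near a fiber which is a Grassmannian $G=G(t,h)$, $2t<h$, with normal bundle $\Omega^1_G$, every projective birational contraction of a smooth variety has, after completion, a smooth and derived equivalent flop. No symplectic form is needed} (Corollary (4.3) and Theorem (4.4)).
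\vspace{0.12cm}

We do not solve Problem 1. The results concern a formal neighborhood of a fiber. We neither construct equivalences for all rigid flops nor glue local ones.

The fiber does not change when $X$ is cut by a coordinate of $A$, even if the section is singular. In dimension three it is therefore determined by the Du Val section, which explains Example (1). The model for (A) is Mather's theory of stable unfoldings [Mat], with $F$ in the place of the local algebra. Threefold flops were deformed in [K-M 1, \S 11]. The comparison of a functor with its restriction to a hypersurface is used in [Ch] and [Na], and the lifting of kernels by Hochschild cohomology goes back to [To].

Section 1 proves a vanishing theorem. Section 2 constructs the universal flop, and Section 3 treats derived categories. The final section returns to Grassmannians.
\vspace{0.15cm}

\begin{center}
{\bf \S 1. Local flops}
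\end{center}

(1.1). A {\em base} is a scheme $A=\Spec\C[[a_1,\dots,a_N]]$, with closed point $0$. Products of bases are completed. A projective birational morphism is {\em small} if its exceptional locus has codimension at least $2$.

A {\em contraction over $A$} is a projective morphism $X\to A$, with $X$ regular and connected, such that

(i) $\cO_A\to R:=H^0(X,\cO_X)$ is surjective, and $H^i(X,\cO_X)=0$ for $i>0$;

(ii) $X\to\bar X:=\Spec R$ is birational and small;

(iii) the relative canonical bundle $\omega_{X/A}$ is trivial.
\vspace{0.12cm}

A {\em local flop} is a pair $X,X^+$ of contractions over $A$ with the same $\bar X\subset A$. A {\em marking} is a line bundle $M$ on $X$ whose proper transform on $X^+$ is ample. Then
$$X^+=\Proj\bigoplus_{k\geq0}H^0(X,M^k). \eqno{(1.1.1)}$$
A flop of quasi-projective varieties, completed as in the Introduction, is a local flop, since $\bar X$ has rational Gorenstein singularities. We call such local flops {\em algebraic}.
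\vspace{0.12cm}

(1.2). Let $X\to A$ be a contraction. Both schemes are regular, so the tangent complex $T_{X/A}$ is locally a complex of vector bundles $E^0\to E^1$ in degrees $0,1$. Outside the exceptional locus, $X\to A$ is an immersion. Hence $E^0\to E^1$ is injective, and
$$T_{X/A}=N_X[-1]$$
for a sheaf $N_X$. This sheaf has projective dimension at most $1$ and is locally free in codimension $1$. By the Auslander--Buchsbaum formula, $N_X$ is {\em torsion free}.
\vspace{0.12cm}

{\bf Proposition (1.3)}. {\em For an algebraic local flop, $H^q(X,N_X)=0$ for $q>0$.}
\vspace{0.12cm}

{\em Proof}. By flat base change we may work before completion. Assume that $\bar X$ is affine of dimension $n$, that $\omega_X$ is trivial, and that the ambient smooth variety has trivial tangent bundle. The sequence
$$0\to T_X\to\cO_X^{\oplus N}\to N_X\to0 \eqno{(1.3.1)}$$
reduces us to showing $H^q(X,T_X)=0$ for $q\geq2$.

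Let $Z\subset X$ be the exceptional locus. Take a log resolution $f:W\to X$ of $Z$ which is an isomorphism outside $Z$, and put $E:=f^{-1}(Z)_{\rm red}$. The Du Bois complexes [DB] give a triangle
$$\bR f_*\Omega^j_W(\log E)(-E)\to\Omega^j_X\to\underline{\Omega}^j_Z ,$$
whose last term vanishes for $j>\dim Z$. Since $\dim Z\leq n-2$, we obtain
$$\bR f_*\Omega^{n-1}_W(\log E)(-E)\cong\Omega_X^{n-1}\cong T_X .$$
The morphism $W\to\bar X$ is proper, and it maps $W\setminus E$ isomorphically onto the complement of the image of $E$. In this situation Steenbrink's theorem [St, Theorem 2] says that the $q$-th direct image of $\Omega^j_W(\log E)(-E)$ vanishes when $j+q>n$. Take $j=n-1$.
\vspace{0.12cm}

(1.4). Let $F:=X\times_A^{\bL}\{0\}$ be the fiber of an algebraic local flop. It is a projective derived scheme. It is {\em quasi-smooth}, that is, locally the derived zero locus of finitely many functions on a smooth scheme. By base change,
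$$\bR\Gamma(F,\cO_F)=R\otimes^{\bL}_{\cO_A}\C,\qquad
\bR\Gamma(F,T_F)=\bR\Gamma(X,N_X)[-1]\otimes^{\bL}_{\cO_A}\C .$$
Therefore
$$H^i(F,\cO_F)=0\quad(i\geq1),\qquad H^i(F,T_F)=0\quad(i\geq2),\eqno{(1.4.1)}$$
and $H^1(F,T_F)=H^0(X,N_X)\otimes_{\cO_A}\C$ has finite dimension.
\vspace{0.15cm}

\begin{center}
{\bf \S 2. The universal flop}
\end{center}

In this section $X,X^+$ is an algebraic local flop over $A$, with marking $M$ and fiber $F$.
\vspace{0.12cm}

(2.1). We recall the facts on derived schemes that will be used ([Lu, \S\S 4.4, 8.5, 16.5, 19.4]). A {\em deformation} of $F$ over a local $\C$-algebra is a derived scheme over that algebra whose derived central fiber is identified with $F$.

(a) Consider a small extension of Artin local algebras with kernel $I$. The obstruction to lifting a deformation of $F$ lies in $H^2(F,T_F)\otimes I$. If it vanishes, the isomorphism classes of lifts form a torsor under $H^1(F,T_F)\otimes I$. The same holds for deformations of a complex $K$ on a deformed derived scheme, with the groups $\Ext^2(K,K)$ and $\Ext^1(K,K)$.

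(b) (Existence theorem.) Let $Y$ be a proper derived scheme, almost of finite presentation over a Noetherian $J$-adically complete ring. Then bounded above complexes with coherent cohomology on $Y$ are equivalent to compatible systems of such complexes modulo the powers of $J$. The equivalence respects tensor products.

(c) Proper quasi-smooth derived schemes with line bundles, and isomorphisms between them, descend along filtered colimits of base rings.
\vspace{0.12cm}

By (a), (b) and (1.4.1), every line bundle on $F$ lifts, uniquely up to isomorphism, to each formal deformation of $F$ and to each proper deformation over a base. A deformation over a base $B$ has a Kodaira--Spencer map $T_0B\to H^1(F,T_F)$.
\vspace{0.12cm}

{\bf Proposition (2.2)}. {\em There is a projective quasi-smooth family $\cX_0\to\cA_0$ over a smooth pointed variety, with central fiber $F$ and bijective Kodaira--Spencer map. Its completion $\cX\to\cA$ depends only on $F$, up to isomorphism. There is a morphism $\varphi:A\to\cA$ with
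$$X\cong\cX\times^{\bL}_{\cA}A .$$
Moreover, $\cX$ is an ordinary regular scheme.}
\vspace{0.12cm}

{\em Proof}. Put $V:=H^1(F,T_F)$ and let $\cA$ be the completion of $V$ at $0$. The identity of $V$ defines a first order deformation of $F$. By (1.4.1) it extends to a compatible system $F_k$ over the infinitesimal neighborhoods of $0\in\cA$.

Take a high power $L$ of an ample line bundle on $F$. Since $\cO_F$ has finitely many cohomology sheaves, $H^i(F,L)=0$ for $i>0$ and $H^0(F,L)$ defines a closed immersion into some ${\mathbf P}^e$. The bundle $L$ and its sections lift to every $F_k$. Thus the structure sheaves of the $F_k$ form a compatible system of commutative algebras on the formal completion of ${\mathbf P}^e_{\cA}$. By (b) they come from a projective derived scheme over $\cA$. This scheme is quasi-smooth, as one checks on its cotangent complex at closed points. The same argument shows that formal isomorphisms between projective deformations of $F$ are algebraic.

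By (c) we may apply Artin approximation [Ar, Theorem 1.12]. It gives a projective quasi-smooth family $\cX_0$ over an \'etale neighborhood $\cA_0$ of $0\in V$ which agrees with the above family to first order. Let $\cX$ be its completion.

Let $Y$ be any projective deformation of $F$ over a base $B$. Suppose that, modulo $\mathfrak m_B^k$, we have a map $\varphi_k$ to $\cA$ and an isomorphism between $Y$ and $\varphi_k^*\cX$. Lift $\varphi_k$ arbitrarily to the next order. The two resulting lifts of the deformation differ by an element of $V\otimes\mathfrak m_B^k/\mathfrak m_B^{k+1}$. Since the Kodaira--Spencer map of $\cX$ is the identity, we can remove this element by changing the lift of $\varphi_k$. In the limit we get $\varphi:B\to\cA$ with $Y\cong\varphi^*\cX$, and $d\varphi$ is the Kodaira--Spencer map of $Y$. If the latter is bijective, $\varphi$ is an isomorphism. This proves uniqueness. Taking $Y=X$ gives the required $\varphi$.

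Finally, let $x$ be a closed point of $\cX$; it lies in $F$. Near $x$, write $\cX$ as the derived zero locus of functions $g_1,\dots,g_r$ on a smooth $\cA$-scheme $P$. Their pull-backs to $P\times_{\cA}A$ have the ordinary regular scheme $X$ as derived zero locus. Hence these pull-backs are linearly independent in the cotangent space at $x$. The $g_i$ are then independent in the cotangent space of $P$, so $\cX$ is ordinary and regular at $x$.
\vspace{0.12cm}

(2.3). Let $t_1,\dots,t_m$ be part of a coordinate system of a base $B$. The {\em slice} of a $B$-scheme by $t_1,\dots,t_m$ is its derived restriction to the base $\{t_1=\dots=t_m=0\}$. Slicing does not change the fiber.
\vspace{0.12cm}

{\bf Lemma (2.4)}. {\em Let $\cY$ be a regular scheme, projective over a base $B$. If a slice of $\cY$ is a contraction $Y$, then $\cY$ is a contraction over $B$, and $\bar Y$ is the slice of $\bar\cY$.}
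\vspace{0.12cm}

{\em Proof}. The tensor product of $\bR\Gamma(\cY,\cO_{\cY})$ with the Koszul complex of $t_1,\dots,t_m$ is $H^0(Y,\cO_Y)$, placed in degree $0$. By Nakayama's lemma $H^i(\cY,\cO_{\cY})=0$ for $i>0$. It follows that the $t_j$ form a regular sequence on $H^0(\cY,\cO_{\cY})$, with quotient $H^0(Y,\cO_Y)$. Another use of Nakayama's lemma gives (i). In particular $\cY$ is connected.

Both $\cY$ and $\bar\cY$ have dimension $\dim Y+m$, and they have the same functions. So $\cY\to\bar\cY$ is birational. Its exceptional locus is the union of its positive dimensional fibers, and therefore meets $Y$ in the exceptional locus of $Y$. Each component of it contains a closed point, which lies in $Y$. Hence that component has dimension at most $(\dim Y-2)+m$. This is (ii).

The line bundle $\omega_{\cY/B}$ restricts to the trivial bundle on $Y$. Its generator lifts to all orders because $H^1(Y,\cO_Y)=0$. This gives (iii).
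\vspace{0.12cm}

By a {\em small model} of $\bar\cY$ we mean a normal integral scheme with a small projective birational morphism to $\bar\cY$.
\vspace{0.12cm}

{\bf Lemma (2.5)}. {\em In (2.4) let $m=1$ and $t=t_1$. If $\cY'$ is a Cohen--Macaulay small model of $\bar\cY$, then its slice $Y'$ is a Cohen--Macaulay small model of $\bar Y$.}
\vspace{0.12cm}

{\em Proof}. $Y'$ is a Cartier divisor in $\cY'$, so it is Cohen--Macaulay. None of its components lies in the exceptional locus of $\cY'$, and outside that locus it is an open subscheme of $\bar Y$. Hence $Y'$ is integral and birational to $\bar Y$.

A generator of the canonical sheaf of $\cY$ also generates that of $\cY'$, since the two schemes are normal and isomorphic in codimension $1$. Its residue $\theta$ along $t=0$ generates both $\omega_Y$ and $\omega_{Y'}$. The canonical sheaf of the normalization $Y''$ of $Y'$ is $\mathfrak c\cdot\theta$, where $\mathfrak c$ is the conductor ideal. Thus $\theta$ vanishes along no prime divisor of $Y''$.

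Suppose that $Y'\to\bar Y$ is not small. Then some prime divisor of $Y''$ has a center of codimension at least $2$ on $\bar Y$, and hence on $Y$. As $Y$ is regular, this divisor has positive discrepancy, so $\theta$ vanishes along it. This is a contradiction. Therefore $Y'\to\bar Y$ is small. In particular $Y'$ is regular in codimension $1$, and so it is normal.
\vspace{0.12cm}

We call an algebraic local flop {\em rigid} if, before completion, $R^1s_*T_X$ vanishes at $p$. The higher direct images vanish in any case, by the proof of (1.3). By (1.3.1), rigidity means that $T_A\to H^0(X,N_X)$ is surjective. Modulo the maximal ideal this is the Kodaira--Spencer map. So {\em a flop is rigid if and only if its Kodaira--Spencer map is surjective}.
\vspace{0.12cm}

{\bf Theorem (2.6)}. (1) {\em There is a rigid algebraic local flop $\cX,\cX^+$ over $\cA$, depending only on $(F,M\vert_F)$, in which $\cX$ is the family of (2.2).}

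(2) {\em Every algebraic local flop $X,X^+$ over a base $A$ with this marked fiber satisfies
$$X\cong\cX\times^{\bL}_{\cA}A,\qquad X^+\cong\cX^+\times^{\bL}_{\cA}A$$
for some $\varphi:A\to\cA$. It is rigid if and only if it is the product of $\cX,\cX^+$ with a base.}
\vspace{0.12cm}

We call $\cX,\cX^+$ the {\em universal flop} of the marked fiber.
\vspace{0.12cm}

{\em Proof}. Take $\varphi$ from (2.2). Put $B:=A\times\cA$ and $\cY:=\cX\times_{\cA}B$, which is regular. Let $z_1,\dots,z_m$ be coordinates of $\cA$ and put $t_j:=z_j-\varphi^*z_j$. The slice of $\cY$ by $t_1,\dots,t_m$ is the regular scheme $X$. Hence each slice by $t_1,\dots,t_j$, for $0\leq j\leq m$, is regular, and it is a contraction by (2.4). Conditions (i) and (ii) descend from $\cY$ to $\cX$ by faithful flatness, and (iii) follows by restriction to $0\times\cA$. Thus $\cX$ is a contraction. After shrinking $\cA_0$, the variety $\cX_0$ is smooth, has trivial canonical bundle, and is a small resolution of a normal affine subvariety $\bar\cX_0\subset\cA_0$.

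Let $\cM$ be the lift of $M\vert_F$ to $\cX$. Then $\varphi^*\cM\cong M$. Passing to a further \'etale neighborhood, we may assume by Artin approximation that $\cM$ is defined on $\cX_0$. Since $\cX_0\to\bar\cX_0$ is birational and crepant, the section ring of $\cM$ is finitely generated over $\bar\cX_0$ [BCHM, Corollary 1.3.2]. Put
$$\cX_0^+:=\Proj\bigoplus_{k\geq0}H^0(\cX_0,\cM^k).$$
This is a small model of $\bar\cX_0$, on which the proper transform of some $\cM^r$, $r>0$, is an ample line bundle [K-M 2, Lemma 6.2]. It has canonical singularities, so it is Cohen--Macaulay [K-M 2, Theorem 5.22]. Let $\cX^+$ and $\cY^+$ be its pull-backs to $\cA$ and $B$. These base changes are regular morphisms, so $\cY^+$ is a Cohen--Macaulay small model of $\bar\cY$.

Apply (2.5) to $t_1,\dots,t_m$ in turn. The slice $X'$ of $\cY^+$ is a small model of $\bar X$. At the codimension one points of $X'$, the map $\cY^+\to\bar\cY$ is quasi-finite, hence a local isomorphism; the same holds for $\cY$ along $X$. Therefore the proper transform of $M^r$ on $X'$ is the restriction of the above ample line bundle. By (1.1.1), $X'=X^+$. This gives the second isomorphism in (2).

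In particular the slice $X'$ is regular, and it contains all closed points of $\cY^+$. So $\cY^+$ is regular, and hence so is $\cX^+$. After shrinking, $\cX_0\to\bar\cX_0\leftarrow\cX_0^+$ is a flop of smooth varieties. Its completion is determined by $\cX$ and $\cM$, hence by $(F,M\vert_F)$. It is rigid because its Kodaira--Spencer map is bijective.

The argument applies to any algebraic local flop with the same marked fiber. Such a flop is rigid exactly when $d\varphi$ is surjective, that is, when $\varphi$ is a projection in suitable coordinates.
\vspace{0.15cm}

\begin{center}
{\bf \S 3. Derived categories}
\end{center}

(3.1). Let $X,X^+$ be a local flop over $A$, not necessarily algebraic. A {\em kernel} is a complex $K$ with bounded coherent cohomology on $X\times_A^{\bL}X^+$. It defines an $A$-linear functor $D(X^+)\to D(X)$. Composition of functors corresponds to convolution of kernels, and convolution commutes with base change [BFN]. A complex on $X\times_{\bar X}X^+$ gives a kernel by direct image. So the functors $\Psi$ of [Na] are of this form.

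We call $K$ a {\em relative equivalence} if it is invertible under convolution. This holds exactly when its functor is an equivalence: the inverse is then the adjoint functor, whose kernel is the Grothendieck dual of $K$. Let $\mathrm{Eq}(X^+,X)$ be the set of isomorphism classes of relative equivalences. Put
$$HH^i(X/A):=\Ext^i_{X\times_A^{\bL}X}(\cO_\Delta,\cO_\Delta).$$
For a relative equivalence $K$, convolution gives $\cO_A$-linear isomorphisms
$$\Ext^i(K,K)\cong HH^i(X/A).\eqno{(3.1.1)}$$

{\bf Lemma (3.2)}. {\em $HH^1(X/A)=0$, and $HH^2(X/A)=H^0(X,N_X)$ is a torsion free $R$-module.}
\vspace{0.12cm}

{\em Proof}. By the decomposition theorem of Buchweitz and Flenner [B-F],
$$HH^i(X/A)\cong\prod_{j\geq0}H^i\bigl(X,\mathrm{Sym}^j(T_{X/A}[-1])\bigr).$$
In the notation of (1.2), the $j$-th complex locally has the terms $\wedge^aE^0\otimes S^bE^1$, with $a+b=j$, in degree $a+2b$. For $i\leq2$ only $j\leq2$ can contribute. For $j=0$ the complex is $\cO_X$, which has no higher cohomology. For $j=1$ it is $N_X[-2]$. For $j=2$ it begins with $\wedge^2E^0\to E^0\otimes E^1$ in degrees $2,3$. This map is injective because $E^0\to E^1$ is, so it contributes nothing in degrees $\leq2$. Finally, $N_X$ is torsion free by (1.2).
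\vspace{0.12cm}

The obstruction space $HH^2(X/A)$ does not vanish. The point of (3.2) is that obstructions can be tested at the generic point, where the flop is trivial.
\vspace{0.12cm}

{\bf Proposition (3.3)}. {\em Let $\cY,\cY^+$ be a local flop over $B$ whose slice by $t_1,\dots,t_m$ is a local flop $X,X^+$ over $A$. Then restriction is a bijection
$$\mathrm{Eq}(\cY^+,\cY)\to\mathrm{Eq}(X^+,X).$$}

{\em Proof}. Write $B=A\times\Spec\C[[t_1,\dots,t_m]]$. Let $B_k\subset B$ be defined by $(t_1,\dots,t_m)^{k+1}$, and let $Z_k$ be the derived restriction of $\cY\times_B^{\bL}\cY^+$ to $B_k$. Take a relative equivalence $K$ on $Z_0$. By (3.1.1) and (3.2), $\Ext^1(K,K)=0$. Hence a lift $K_k$ of $K$ to $Z_k$ has at most one lift to $Z_{k+1}$, up to isomorphism of lifts. By (2.1)(b), the restriction map is injective.

We show that $K_k$ does lift. The obstruction $o$ lies in a finite direct sum of copies of $\Ext^2(K,K)$, which is a torsion free $R$-module. Localize at the generic point $\eta$ of $\bar X$. There $X$ and $X^+$ both become $\Spec k(\eta)$. On underlying complexes of vector spaces, convolution becomes the tensor product. Since $K_\eta$ is invertible, its cohomology is one-dimensional, and so $K_\eta\cong\cO_\Delta[j]$ for some $j$.

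Both $\cY$ and $\cY^+$ are isomorphic to $\bar\cY$ near $\eta$. Thus the diagonal provides compatible lifts of $K_\eta$ to all orders. Since $\Ext^1(K_\eta,K_\eta)=0$, the lift $(K_k)_\eta$ is the diagonal one. It therefore lifts further, which means $o_\eta=0$. By torsion freeness $o=0$.

We get a compatible system $(K_k)$, and by (2.1)(b) a complex ${\mathcal K}$ on $\cY\times_B^{\bL}\cY^+$. Its slice $K$ is bounded, so ${\mathcal K}$ is bounded by Nakayama's lemma. Lift the inverse of $K$ in the same way. The two convolutions of these lifts are lifts of the diagonals of $X$ and $X^+$. Since $HH^1(X/A)=HH^1(X^+/A)=0$, they are the diagonals of $\cY$ and $\cY^+$. Hence ${\mathcal K}$ is a relative equivalence.
\vspace{0.12cm}

{\bf Theorem (3.4)}. {\em In the situation of (2.6), pull-back by $\varphi$ is a bijection
$$\mathrm{Eq}(\cX^+,\cX)\to\mathrm{Eq}(X^+,X).$$
In particular, two algebraic local flops with isomorphic marked fibers either both admit a relative equivalence or both admit none.}
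\vspace{0.12cm}

{\em Proof}. Use the flop $\cY,\cY^+$ over $B=A\times\cA$ from the proof of (2.6). Its slice along $0\times\cA$ is $\cX,\cX^+$, and its slice along the graph of $\varphi$ is $X,X^+$. Both restriction maps are bijective by (3.3). Pull-back by the projection $B\to\cA$ is a section of the first one, hence is its inverse. Its composite with the second one is $\varphi^*$.
\vspace{0.12cm}

Taking $X^+=X$, we see that the group of relative autoequivalences of $X$ also depends only on $F$.
\vspace{0.15cm}

\begin{center}
{\bf \S 4. Stratified Mukai flops}
\end{center}

(4.1). We use the notation of [Na]. Let $\dim H=h$, let $1\leq t<h/2$, and put $G:=G(t,H)$, with universal bundles $\tau$ and $q$. Write $T:=T_G=\tau^*\otimes q$ and $\Omega:=T^*$. The vector bundle $E:=E(H)$ is a non-split extension
$$0\to\Omega\to E\to\cO_G\to0 .$$
Its class $c\in H^1(G,\Omega)$ is a non-zero multiple of the hyperplane class. The total spaces $E(H)$ and $E(H^*)$ map to $\End(H)$ and form the stratified Atiyah flop. Their exceptional loci have codimension $h-2t+2\geq3$. The slice by the trace is the stratified Mukai flop of $T^*G$, whose base is
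$$\bar N^t:=\{\phi\in\End(H);\ \phi^2=0,\ \mathrm{rank}\,\phi\leq t\}.$$
This variety is normal [K-P], so $\C[\bar N^t]=\bigoplus_kH^0(G,S^kT)$.
\vspace{0.12cm}

{\bf Lemma (4.2)}. {\em For all $k\geq0$, the bundles $S^kT$ and $T\otimes S^kT$ have no higher cohomology, and $H^1(G,E\otimes S^kT)=0$.}
\vspace{0.12cm}

{\em Proof}. The first two bundles are sums of bundles $\Sigma^\lambda\tau^*\otimes\Sigma^\mu q$ with $\lambda,\mu$ partitions. By Bott's theorem these have no higher cohomology. More precisely, $S^kT$ is the sum of the $\Sigma^\lambda\tau^*\otimes\Sigma^\lambda q$, over the partitions $\lambda$ of $k$ with at most $t$ rows. Such a summand has weight
$$(\lambda_1,\dots,\lambda_t\mid0,\dots,0,-\lambda_t,\dots,-\lambda_1),$$
with at least one zero after the bar. Its sections form the irreducible $GL(H)$-module $V_\lambda$ with this weight. Thus $\C[\bar N^t]=\bigoplus_\lambda V_\lambda$.

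Tensoring with $\Omega$ lowers one entry before the bar by $1$ and raises one entry after it by $1$. The new weight is dominant unless the entries next to the bar are $(-1\mid0)$, $(0\mid1)$ or $(-1\mid1)$. In the first two cases there is no cohomology. The third case occurs exactly once when $\lambda_t=0$, and gives $H^1=V_\lambda$. Hence, as $GL(H)$-modules,
$$Q:=\bigoplus_kH^1(G,\Omega\otimes S^kT)\cong\bigoplus_{\lambda_t=0}V_\lambda\cong\C[\bar N^{t-1}].$$
By the sequence in (4.1), $\bigoplus_kH^1(G,E\otimes S^kT)$ is the quotient of $Q$ by $\C[\bar N^t]\cdot c$.

Let $f\in\C[\bar N^t]$ annihilate $c$. The fiber of $T^*G$ over a point $\phi$ of rank $t-1$ is a projective space $P\subset G$ of dimension $h-2t+1$. Restrict to this fiber and apply $\Omega\vert_P\to\Omega^1_P$. The class $c$ goes to a non-zero element of $H^1(P,\Omega^1_P)$, so $f(\phi)=0$. Consequently $\C[\bar N^t]\cdot c$ surjects onto $\C[\bar N^{t-1}]$. Since $Q$ is multiplicity free, $\C[\bar N^t]\cdot c=Q$.
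\vspace{0.12cm}

{\bf Corollary (4.3)}. {\em The stratified Atiyah flop is rigid. Completed at $0$, it is the universal flop of the stratified Mukai flop.}
\vspace{0.12cm}

{\em Proof}. The tangent bundle of the total space $E(H)$ is an extension of the pull-backs of $T$ and $E$. The direct image of $\cO_{E(H)}$ on $G$ is $\bigoplus_kS^kE^*$, and each $S^kE^*$ is filtered by bundles $S^jT$. So the tangent bundle has $H^1=0$ by (4.2). The two flops have the same marked fiber, because one is a slice of the other. By (2.6), the stratified Atiyah flop is the product of the universal flop with a base. This base is a point, since $0$ is the only point whose fiber has dimension $\dim G$.
\vspace{0.12cm}

For $t=1$ and $r=0$, the next theorem is the local form of the equivalences for standard flops and Mukai flops.
\vspace{0.12cm}

{\bf Theorem (4.4)}. {\em Let $X\to\bar X$ be a projective birational morphism from a smooth variety to a normal variety. Assume that the reduced fiber over $p\in\bar X$ is $G$, and that its normal bundle $N$ is $\Omega\oplus\cO_G^{\oplus r}$ or $E\oplus\cO_G^{\oplus r}$. Then, after completion at $p$, $X$ is one side of a local flop $X,X^+$ which is a slice of the product of the stratified Atiyah flop with $\C^r$. This flop has a relative equivalence $D(X^+)\cong D(X)$.}
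\vspace{0.12cm}

{\em Proof}. Let $\cY,\cY^+$ be the product in question, over the completion $B$ of $\End(H)\times\C^r$. Each $S^kN^*$ is filtered by bundles $S^jT$. In particular $H^1(G,T\otimes N^*)=0$, so the first infinitesimal neighborhood of $G$ in $X$ is split. The inclusion $N\subset E\oplus\cO_G^{\oplus r}$ therefore embeds this neighborhood in $\cY$. The obstructions to extending this morphism to the higher neighborhoods lie in
$$H^1\bigl(G,(T\oplus E\oplus\cO_G^{\oplus r})\otimes S^kN^*\bigr),$$
and they vanish by (4.2). We obtain a morphism between the formal completions of $X$ and $\cY$ along $G$. It is surjective on conormal bundles, so it is a closed immersion.

If $N=E\oplus\cO_G^{\oplus r}$, it is an isomorphism. Otherwise its image is a regular divisor. The ideal of this divisor restricts on $G$ to the trivial subbundle $\ker(E^*\to T)$ of the conormal bundle, which is spanned by the trace. Since $H^1(G,S^jT)=0$ for all $j$, the trace lifts to a generator $g$ of the ideal. The graded ring of functions on $E(H)\times\C^r$ is generated in degree one, because its quotient by the trace is. Hence we may write
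$$g=\mathrm{trace}+g',\qquad g'\in\mathfrak m_B^2 .$$
By the existence theorem, the completion of $X$ at $p$ is $\cY$ in the first case, and the slice of $\cY$ by $g$ in the second.

In the first case put $X^+:=\cY^+$. In the second let $X^+$ be the slice of $\cY^+$ by $g$. It is regular, because $dg$ equals the differential of the trace at every closed point. Both slices satisfy (i) and (iii) of (1.1). They satisfy (ii) because the exceptional loci of $\cY$ and $\cY^+$ have codimension at least $3$.

By [CKL] and [Ca], the stratified Mukai flop has an equivalence whose kernel is a sheaf on the fiber product over $\bar N^t$. After completion this is a relative equivalence. By (3.3) it lifts to $\cY,\cY^+$, and the lift restricts to $X,X^+$.
\vspace{0.12cm}

{\bf Example (4.5)}. Let $t\geq2$ and $r=0$, and take for $g'$ a quadratic form which does not vanish identically on $\bar N^{t-1}$. The slice by $\mathrm{trace}+g'$ contains $G$ with normal bundle $\Omega$. Its base is singular only along $\bar N^{t-1}\cap\{g'=0\}$, so it is not isomorphic to the stratified Mukai flop. By (3.3), the relative equivalences of the two flops nevertheless correspond bijectively.

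\end{document}
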